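\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}\newcommand{\Q}{\mathbb Q}
\newcommand{\Prob}{\mathrm{Prob}}\newcommand{\dist}{\mathrm{dist}}
\newcommand{\one}{\mathbf 1}\newcommand{\e}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Localising the PAM without independence]{Localising the parabolic Anderson model\\ without independence or mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The parabolic Anderson model concentrates on one island for many i.i.d.\ potentials, but duplicating part of the potential can split the solution in two. We ask which kinds of dependence can have this effect. We prove that, in every dimension, a finitely-valued potential with uniformly finite energy localises the solution on a single island, whose radius has the optimal order $(\log t)^{1/d}$. Neither stationarity nor mixing is assumed, so the result covers the Ising and Potts models at every positive temperature. For unbounded potentials with isolated peaks, we prove complete localisation provided that the height of a peak cannot be predicted from the rest of the field to a precision of about $1/t$. This applies to the Gaussian free field in $d\ge3$, and to duplicated Pareto potentials with polynomially small copying errors.
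\end{abstract}
\maketitle

\section{Introduction}

\subsection{Localisation and dependence}
Let $\xi:\Z^d\to\R$ be a random potential and let $\Delta f(z)=\sum_{y\sim z}(f(y)-f(z))$. The parabolic Anderson model (PAM) is the equation
\[
\partial_tu(t,z)=\Delta u(t,z)+\xi(z)u(t,z),\qquad u(0,\cdot)=\one_{\{0\}} .
\]
We work with the Feynman--Kac solution and its total mass,
\[
u(t,z)=\E_0\Big[e^{\int_0^t\xi(X_s)ds}\,\one\{X_t=z\}\Big],\qquad U(t)=\sum_zu(t,z),
\]
where $X$ is the random walk with generator $\Delta$. One expects most of the mass to end up on a single small \emph{island}. If one site suffices, that is, if $\max_zu(t,z)/U(t)\to1$ in probability, the model is said to \emph{completely localise}.

Muirhead, Pymar and Sidorova \cite{MPS1} discovered that dependence can break this picture. They take a Pareto potential on $\Z$ and copy $\xi(n)$ to $-n$ independently with probability $p\in(0,1)$. When the Pareto parameter lies in $(1,2)$, two distant sites share the mass with non-vanishing probability. They asked what kind of duplication makes complete localisation fail. We consider the question for general dependence:
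\begin{quote}
\emph{How little randomness needs to be left at each site, once all the other sites are known, for the solution to choose a single island?}
\end{quote}
For potentials with finitely many values, we show that any fixed positive amount is enough. For unbounded potentials with isolated peaks, it is enough that the peaks are uncertain on a scale slightly above $1/t$.

\subsection{Earlier work on localisation}
The subject goes back to \cite{GM90}; see \cite{K} for a survey. For i.i.d.\ potentials, complete localisation has been proved for Pareto \cite{KLMS}, exponential \cite{LM} and Weibull \cite{ST,FM} tails. For double-exponential tails the mass lies on one bounded island \cite{BKS}, a result which sharpens \cite{GKM07}. Bounded potentials are harder, because the islands grow with time. Sznitman \cite{Sz} reduced the number of islands to $t^{o(1)}$ for Poissonian obstacles. For independent hard obstacles in $d\ge2$, Ding and Xu \cite{DX1,DX2} proved localisation in one ball of radius of order $(\log t)^{1/d}$, and the profile in this ball was identified in \cite{DFSX}.

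Much less is available under dependence. Moment asymptotics appear in \cite{GM00}, and almost sure growth rates for some continuum fields in \cite{GKM00}. The top of the spectrum of $\Delta+\xi$ for correlated Gaussian potentials, including the free field, is described in \cite{CLZ}. Apart from the duplicated models of \cite{MPS1,MPS2}, we know of no published one-island theorem for a dependent potential on the lattice.

\subsection{Potentials of finite energy}
We write $\Prob$ and $\mathrm E$ for the law of $\xi$ and its expectation, and $\mathcal F_z$ for the $\sigma$-algebra generated by $\{\xi(y):y\ne z\}$. Distances are taken in the supremum norm $|\cdot|$, and $B(x,r)$ is the box of radius $r$ around $x$. An event holds \emph{with high probability} (w.h.p.) if its probability tends to one as $t\to\infty$.

Suppose that $\xi$ takes values in a finite set $S\subset\R$. We say that it has \emph{finite energy} if there is $\delta>0$ such that
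\begin{equation}\label{fe}
\delta\le\Prob\big(\xi(z)=\max S\,\big|\,\mathcal F_z\big)\le1-\delta\qquad\text{almost surely, for all }z\in\Z^d .
\end{equation}
This is a uniform version of the condition under which Burton and Keane \cite{BuK} proved uniqueness of the infinite percolation cluster. It also implies uniqueness of the island.

\begin{theorem}[One-island localisation]\label{main1}
Let $d\ge1$ and let $\xi$ have finite energy. There are constants $C,c>0$, depending only on $d$, $S$ and $\delta$, and a $\Z^d$-valued process $Z_t$ determined by $\xi$, such that w.h.p.
\begin{equation}\label{loc}
\frac1{U(t)}\sum_{|z-Z_t|>r(\log t)^{1/d}}u(t,z)\le Ce^{-cr}+\frac1t\qquad\text{for all }r\ge0 .
\end{equation}
The radius has the optimal order, since w.h.p.\ $\max_zu(t,z)\le CU(t)/\log t$.
\end{theorem}

\begin{remark}
The theorem applies to any non-constant function of the spin in a finite-spin Gibbs field with uniformly summable interactions. This includes all Gibbs states of the Ising and Potts models at any positive temperature, whether critical or not, and whether translation invariant or not. It also applies to an \emph{arbitrary} $S$-valued field after each site is independently resampled with a fixed positive probability from a fixed law of full support. Finally, it applies to the duplication scheme of \cite{MPS1} with any non-degenerate finitely supported law and any $p<1$. So partial duplication never splits the solution in this class.
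\end{remark}

\begin{remark}
No mixing condition can take the place of \eqref{fe}. Let $\psi$ be i.i.d.\ and uniform on $\{1,2\}$, and put $\xi=-\Delta\psi/\psi$. This potential is stationary, finitely-valued and has a finite range of dependence. By the classical ground state transform, $u(t,z)\psi(z)/\psi(0)$ is the transition probability of a reversible walk with conductances $\psi(x)\psi(y)$. Hence $U(t)\ge1/2$, while $\max_zu(t,z)\le Ct^{-d/2}$ by Nash's inequality.
\end{remark}

\subsection{Unbounded potentials}
Fix a height function $h$ of one of two types. Either $h(n)=n^{d/\alpha}$ with $\alpha>d$, and then we put $\theta_c=1-d/\alpha$. Or $h(n)$ is a positive multiple of a positive power of $\log n$, and then we put $\theta_c=1$. We assume that the following hold, as $n\to\infty$, for some $\kappa>0$ and $\theta\in(0,\theta_c)$.
\begin{enumerate}[(H1)]
\item \emph{The peaks have height $h$.} We have $\sup_z\Prob(\xi(z)>h(n))\le n^{-d+o(1)}$ and $\sup_z\mathrm E|\xi(z)|^\kappa<\infty$. For each $\e>0$, $\Prob(\max_{|z|\le n}\xi(z)>h(n^{1-\e}))\to1$.
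\item \emph{The peaks are isolated.} With probability tending to one, no two distinct sites of $B(0,n^{1+\kappa})$ within distance $(\log n)^5$ of each other both have potential above $h(n)$.
\item \emph{The peaks are unpredictable.} For all large $n$, all $|z|\le n^{1+\kappa}$ and all $\mathcal F_z$-measurable random variables $m$,
\[
\Prob\big(\xi(z)>h(n),\ |\xi(z)-m|\le n^{-\theta}\big)\le n^{-d-\kappa}.
\]
\end{enumerate}

\begin{theorem}[Complete localisation]\label{main2}
Let $d\ge1$. Under {\rm(H1)--(H3)} the PAM completely localises.
\end{theorem}

\begin{cor}\label{examples}
The PAM completely localises for each of the following potentials.
\begin{enumerate}[\rm(a)]
\item A stationary Gaussian field whose covariance tends to zero at infinity and for which $\mathrm{Var}(\xi(0)\,|\,\mathcal F_0)>0$. An example is the Gaussian free field in $d\ge3$.
\item A field for which each $\xi(z)$ has a conditional density, given $\mathcal F_z$, lying between two fixed positive multiples of a fixed Weibull density, or of a fixed Pareto density with parameter $\alpha>d$.
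\item The field $\zeta(z)+(1+|z|)^{-\theta'}\omega(z)$ with $0\le\theta'<1-d/\alpha$. Here $\zeta$ is an i.i.d.\ Pareto field with parameter $\alpha>d$, modified by copying each value in $\{z_1>0\}$ to its mirror image in $\{z_1<0\}$ independently with probability $p\in[0,1]$. The field $\omega$ is i.i.d.\ uniform on $[0,1]$ and independent of $\zeta$.
\end{enumerate}
\end{cor}

\begin{remark}
The model of \cite{MPS1} satisfies (H1) and (H2), and violates (H3) with $m=\xi(-z)$. So (H3) cannot be dropped, and part (c) shows that the delocalisation found there needs almost exact copies. At time $t$ the relevant peaks lie at distance $n=t^{1/\theta_c+o(1)}$, so that $n^{-\theta_c}$ is roughly $1/t$. This is the natural precision: changing the potential by at most $1/t$ changes $u(t,\cdot)$ by a factor of at most $e$.
\end{remark}

\subsection{Heuristics for the absence of ties}\label{s:heu}
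An island $K$ with principal eigenvalue $\lambda(K)$ contributes about $e^{t\lambda(K)}$, discounted by the cost of reaching it. The task is to exclude a tie between two islands. In the i.i.d.\ case one can use that the islands are nearly Poissonian and that the cost is nearly a deterministic function of position \cite{BKS,DX2}. Neither fact is available here.

Instead we freeze the potential outside $K$. This determines a threshold $m_K$ above which $\lambda(K)$ makes $K$ dominate. Only boundedly many of the boxes that we use can dominate at once, so $\sum_K\Prob(\lambda(K)\ge m_K)\le C$. It is therefore enough to prove a relative form of the Wegner estimate: for a polynomially small $w$,
\begin{equation}\label{wegner}
\Prob\big(m_K-w\le\lambda(K)<m_K\big)\ll\Prob\big(\lambda(K)\ge m_K\big).
\end{equation}

For discrete potentials, Wegner estimates are usually obtained from Sperner's theorem \cite{BoK}. That approach fails under \eqref{fe}. For example, the law on $\{\pm1\}^{2k}$ proportional to $\exp(-|\sum_i\sigma_i|)$ has finite energy, yet $\sum_i\sigma_i=0$ with probability bounded away from zero. The difference in our setting is that sites influence $\lambda(K)$ on many different scales. Raising the potential at a typical site at distance $\e\log t$ from the island increases $\lambda(K)$ by an amount between $t^{-C\e}$ and $t^{-\e'}$. Finite energy makes the cost of this change bounded, uniformly in $\e$. A tie can thus be turned into a victory by any one of many distinguishable margins, and \eqref{wegner} follows.

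\subsection{Future work}
Our results hold in probability, and we do not know whether two islands suffice almost surely under \eqref{fe}. We also do not treat hard obstacles, bounded potentials with continuous laws, or tails near the double-exponential class.

\section{Outline of proof}

\textbf{Step 1: Thresholds.} After collecting standard facts in Section \ref{s:pre}, we construct the thresholds $m_K$ in Section \ref{s:paths}. This step is deterministic and serves both theorems. Sorting paths by the best island that they visit is a familiar idea \cite{GKM07,BKS,DX1}. We implement it by repeatedly deleting the maximum point of the principal eigenfunction.

\smallskip
\textbf{Step 2: Sparse islands.} In Section \ref{s:isl} we show that finite energy makes the favourable regions small and sparse. The coarse-graining follows the spirit of the clearings in \cite{Sz} and the low-density boxes in \cite{DX2}.

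\smallskip
\textbf{Step 3: Excluding ties.} Section \ref{s:ties} proves a version of \eqref{wegner}, and so produces a winning box of polylogarithmic size. The case $d=1$ needs an additional argument.

\smallskip
\textbf{Step 4: The size of the island.} In Section \ref{s:size} we reduce the radius to order $(\log t)^{1/d}$ and complete the proof of Theorem \ref{main1}. The idea of weighing the probability cost of removing obstacles against the gain in eigenvalue comes from \cite{DX1,DFSX}.

\smallskip
\textbf{Step 5: Unbounded potentials.} In Section \ref{s:unb} we combine Step 1 with (H3) to prove Theorem \ref{main2} and Corollary \ref{examples}.

\section{Preliminaries}\label{s:pre}

Throughout, $t$ is large, and $C,c$ are positive constants, independent of $t$, which may change from line to line. Put $H=\Delta+\xi$. For a finite set $D$, let $\lambda(D)$ be the largest eigenvalue of $H$ on $D$ with Dirichlet boundary conditions, and let $p^D_s(x,y)$ be the corresponding heat kernel. The \emph{weight} of a set of paths is its contribution to the Feynman--Kac expectation. Principal eigenfunctions $\phi$ are taken non-negative and $\ell^2$-normalised, and are extended by zero. Thus $H\phi\ge\lambda(D)\phi$ on all of $\Z^d$.

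\begin{lemma}\label{basic}
Let $\phi$ be a principal eigenfunction of $D$, and let $\lambda=\lambda(D)$.
\begin{enumerate}[\rm(a)]
\item $p^D_s(x,y)\le e^{s\lambda}$ and $p_s^D(x,y)\phi(x)\le e^{s\lambda}\phi(y)$.
\item $e^{s\lambda}\phi(x)/\|\phi\|_\infty\le\sum_yp^D_s(x,y)\le|D|^{1/2}e^{s\lambda}$.
\item If $|\xi|\le A$ on $D$, then $\phi(y)\ge\phi(x)/(2A+2d)$ for neighbours $x,y\in D$. If also $D$ is a box, then $p_s^D(x,y)\ge e^{-(A+2d)s}s^m/m!$, where $m=\|x-y\|_1$.
\item If $\phi$ is maximal at $x$, then $\xi(x)\ge\lambda$.
\item Raising $\xi(x)$ by $v>0$ raises $\lambda$ by an amount in $[v\phi(x)^2,v\phi'(x)^2]$, where $\phi'$ is a principal eigenfunction after the change.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) follow from the spectral theorem, the symmetry of $p^D_s$ and the identity $\sum_yp_s^D(x,y)\phi(y)=e^{s\lambda}\phi(x)$. The eigenvalue equation gives (d) and the first claim of (c). The second claim of (c) follows by keeping one shortest path. For (e), use $\phi$ and $\phi'$ as test functions.
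\end{proof}

We also use standard random walk estimates \cite{LL}. For $s\ge1$ we have $\P_0(X_s=y)\le Cs^{-d/2}e^{-|y|/\sqrt s}$, and $\P_0(X_s=y)\ge cs^{-d/2}$ when $|y|\le2\sqrt s$. Moreover $\sup_{s'\le s}\E_0e^{|X_{s'}|/\sqrt s}\le C$, and the laws of $X_s$ under $\P_x$ and $\P_y$ differ by at most $C|x-y|/\sqrt s$ in total variation.

\section{Significant paths}\label{s:paths}

Put $L=\lceil(\log t)^4\rceil$ and $P=(\log t)^6$. In this section we are given deterministic numbers
\[
t\le n\le t^C,\qquad 1\le A\le t^C,\qquad|\lambda_*|\le A,\qquad0<w\le1,
\]
and we assume that $|\xi|\le A-1$ on $\Lambda=B(0,2n)$. Paths are killed on leaving $\Lambda$. Let $U_\Lambda$ be the total weight of paths of duration $t$ from the origin, and let $\Q$ be the probability measure obtained by normalising the weights. We write $\tau_F$ for the hitting time of a set $F$, and $T_F$ for the time spent in $F$ up to time $t$.

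\subsection{Cells and thresholds}
A \emph{cell} is a box $K\subset\Lambda$ of radius $O(L)$. Let $\partial K$ be the set of endpoints of the edges joining $K$ to its complement. We call $K$ \emph{insulated} if every $\phi\ge0$ supported in $\Lambda$ with $H\phi\ge(\lambda_*-w)\phi$ satisfies
\[
\phi\le e^{-(\log t)^2}\|\phi\|_\infty\qquad\text{on }\partial K .
\]
Let $\hat U_K(t)$ be the value taken by $U_\Lambda$ when the potential is lowered to $-A$ on $K$. Define
\[
V_K=e^{t\lambda_*}+\hat U_K(t),\qquad
W_K(\lambda)=\E_0\Big[e^{\int_0^{\tau_K}\xi(X_s)ds+(t-\tau_K)\lambda};\ \tau_K\le t,\ X_{[0,\tau_K]}\subset\Lambda\Big].
\]
The function $W_K$ is continuous and increases to infinity. The \emph{threshold} of $K$ is
\[
m_K=\min\big\{\lambda\ge\lambda_*-P/t:\ W_K(\lambda)\ge e^{3P}V_K\big\},
\]
and we say that $K$ \emph{wins} if $\lambda(K)\ge m_K$. The key point is that $V_K$, $W_K$ and $m_K$ \emph{do not depend on the potential inside $K$}.

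\subsection{Classes of paths}
Let $D_1=\Lambda$. Given $D_k\neq\emptyset$, let $\lambda_k=\lambda(D_k)$, let $x_k$ be a maximum point of a principal eigenfunction $\phi_k$ of $D_k$, and put $D_{k+1}=D_k\setminus\{x_k\}$. The \emph{class} of a path is the smallest $k$ for which it visits $x_k$. A path of class $k$ stays in $D_k$. A class is \emph{high} if $\lambda_k\ge\lambda_*$. A path is \emph{attached} to $K$ if its class $k$ is high and $x_k\in K$.

Let $U^{(k)}$ be the weight of class $k$, and put $v_k(s,y)=e^{-s\lambda_k}p_s^{D_k}(x_k,y)$. By Lemma \ref{basic},
\begin{equation}\label{vk}
1\le\sum_yv_k(s,y)\le|\Lambda|^{1/2},\qquad v_k(s,y)\le\phi_k(y)/\phi_k(x_k).
\end{equation}
With $\tau=\tau_{\{x_k\}}$, let
\[
b_k=\E_0\Big[e^{\int_0^\tau(\xi(X_s)-\lambda_k)ds};\ \tau\le t,\ X_{[0,\tau]}\subset D_k\Big].
\]
The Markov property at $\tau$ and \eqref{vk} give, for any set $F$,
\begin{gather}
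e^{t\lambda_k}b_k\le U^{(k)}\le e^{t\lambda_k}b_k\,\sup_{s\le t}\sum_yv_k(s,y),\label{uk}\\
\Q(X_t\in F\,|\,\text{class }k)\le\sup_{s\le t}\sum_{y\in F}v_k(s,y).\label{end}
\end{gather}

\begin{lemma}\label{compare}
Every cell $K$ satisfies $U_\Lambda\ge e^{-P}W_K(\lambda(K))$. If $K$ is insulated, then:
\begin{enumerate}[\rm(a)]
\item for each high class $k$ with $x_k\in K$ and each $s\le t$, we have $\sum_{y\notin K}v_k(s,y)\le t^{-2}$;
\item the paths attached to $K$ have weight at most $e^PW_K(\lambda(K))$, and there are none unless $\lambda(K)\ge\lambda_*-P/t$;
\item all the other paths together have weight at most $e^PV_K$.
\end{enumerate}
If $K$ is insulated for $\xi$, then {\rm(a)--(c)} also hold for the potential $\xi+w\one_K$.
\end{lemma}

\begin{proof}
By Lemma \ref{basic}(b,c), we have $\sum_yp_s^K(x,y)\ge e^{s\lambda(K)-CL\log t}$ for all $x\in K$. The first claim follows from the Markov property at $\tau_K$.

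Now let $K$ be insulated, let $k$ be high and let $s\le2t$. Consider the paths of duration $s$ in $D_k$, started from $x_k$, that use an edge between $K$ and its complement. We decompose at such a jump, and apply \eqref{vk} before it and Lemma \ref{basic}(b) after it. The weight of these paths is at most
\[
2t\cdot2d|\Lambda|\cdot e^{-(\log t)^2}|\Lambda|^{1/2}e^{s\lambda_k}\le t^{-2}e^{s\lambda_k}.
\]
This proves (a). Together with \eqref{vk} it also shows that
\begin{equation}\label{stay}
\text{the paths from $x_k$ that never use such an edge have weight at least }\tfrac12e^{s\lambda_k}.
\end{equation}

If $x_k\in K$, then \eqref{stay} gives $e^{t\lambda_k}\le2|K|^{1/2}e^{t\lambda(K)}$. In particular $\lambda(K)\ge\lambda_*-P/t$. By the Markov property at $\tau_K$,
\[
U^{(k)}\le|\Lambda|^{1/2}W_K(\lambda_k)\le2|\Lambda|\,W_K(\lambda(K)).
\]
Summing over $k$ gives (b).

We turn to (c). The paths whose class is not high all stay in one set $D_j$ with $\lambda_j<\lambda_*$, so their weight is at most $|\Lambda|^{1/2}e^{t\lambda_*}$. Since $L\log t=o(P)$, it remains to prove that
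\begin{equation}\label{surgery}
e^{t\lambda_k}b_k\le e^{CL\log t}\,\hat U_K(t)\qquad\text{for high $k$ with }x_k\notin K .
\end{equation}
Write $b_k=b'+b''$, where $b'$ comes from the paths that avoid $K$ before $\tau$. By \eqref{stay}, $\hat U_K(t)\ge\frac12e^{t\lambda_k}b'$.

Cut each path counted in $b''$ at its first visit to $K$, at a site $x$, and at its last exit from $K$ before $\tau$, from a site $y$. Compute weights for the potential $\xi-\lambda_k$. Let $\nu_x(ds_1)$ be the weight of the first pieces of duration $s_1$. Let $\nu'_y(ds_3)$ be the weight of the last pieces of duration $s_3$, including the jump out of $K$. The middle pieces of any given duration have weight at most one, by Lemma \ref{basic}(a). Hence $b''\le tI$, where
\[
I=\sum_{x,y\in K}\iint\one\{s_1+s_3\le t\}\,\nu_x(ds_1)\,\nu'_y(ds_3).
\]
We now build paths of duration $t+1/A$ for the lowered potential. Follow a first piece, and go from $x$ to $y$ inside $K$ in a time $s_2\in[1/(2A),1/A]$. Then follow a last piece, and stay outside $K$ for the remaining time. The pieces can be recovered from the resulting path. By Lemma \ref{basic}(c) and \eqref{stay},
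\[
e\,\hat U_K(t)\ge\hat U_K(t+1/A)\ge e^{t\lambda_k}e^{-CL\log t}I .
\]
This proves \eqref{surgery}, and hence (c).

Finally, for the potential $\xi+w\one_K$, the eigenfunctions of high classes still satisfy $H\phi_k\ge(\lambda_*-w)\phi_k$. So the same proof applies.
\end{proof}

\begin{prop}\label{race}
\begin{enumerate}[\rm(a)]
\item Suppose that $K$ wins and that $K'\supseteq K$ is an insulated cell. Then $U_\Lambda\ge e^{2P}V_{K'}$, the path is attached to $K'$ with $\Q$-probability at least $1-e^{-P}$, and $\Q(X_t\notin K')\le2t^{-2}$.
\item Suppose that $K$ is insulated, that $U_\Lambda\ge e^{t\lambda_*}$, and that $\Q(T_K\ge7P/w)\ge e^{-P}$. Then $\lambda(K)\ge m_K-w$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) We have $U_\Lambda\ge e^{-P}W_K(\lambda(K))\ge e^{2P}V_K\ge e^{2P}V_{K'}$. Now apply Lemma \ref{compare}(c), then Lemma \ref{compare}(a) and \eqref{end}.

(b) For the potential $\xi+w\one_K$, the total weight is at least $e^{6P}U_\Lambda\ge\frac12e^{6P}V_K$. This change leaves $V_K$ and $W_K$ unaltered, and raises $\lambda(K)$ by $w$. By Lemma \ref{compare}(b,c), we must have $\lambda(K)+w\ge\lambda_*-P/t$ and $W_K(\lambda(K)+w)\ge e^{3P}V_K$.
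\end{proof}

\section{Islands in a potential of finite energy}\label{s:isl}

In Sections \ref{s:isl}--\ref{s:size} we assume \eqref{fe}. Adding a constant to $\xi$ does not change $u/U$. After doing so, and decreasing $\delta$ if necessary, we may assume that $\xi$ takes values in $\{0\}\cup[1-A,-\delta]$ for a constant $A$. A site with $\xi(z)<0$ is a \emph{trap}. To \emph{remove} a trap is to reset its value to zero.

For a finite set $F$, let $\xi^F$ be the potential with all traps in $F$ removed, and write $\xi^x$ for $\xi^{\{x\}}$. Given the values outside $F$, we have $\xi=\xi^F$ with probability at least $\delta^{|F|}$. Hence, for any event $\mathcal B$,
\begin{equation}\label{switch}
\Prob(\xi^F\in\mathcal B)\le\delta^{-|F|}\,\Prob(\xi\in\mathcal B).
\end{equation}

\subsection{Clear blocks}
Partition $\Z^d$ into cubes of side $\ell$, called \emph{blocks}. There is $c_0=c_0(d,\delta)\in(0,1)$ with the following property. If $\ell\ge2$, and $\zeta\le0$ is at most $-\delta$ on at least $\delta\ell^d/4$ sites of the block containing $x$, then
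\begin{equation}\label{kill}
\E_x\,e^{\int_0^{\ell^2}\zeta(X_s)ds}\le1-c_0 .
\end{equation}
Indeed, with probability bounded below, the walk is at one of these sites at time $\ell^2-1$ and stays there for a unit of time. We now fix the scales
\[
\ell_1=\Big\lfloor\Big(\frac{\log t}{4\log(1/\delta)}\Big)^{1/d}\Big\rfloor,\qquad
\ell=\Big\lfloor\ell_1\sqrt{\frac{c_0}{32d\pi^2}}\Big\rfloor,\qquad
\gamma=\frac{c_0}{8\ell^2}\ge\frac{4d\pi^2}{\ell_1^2}.
\]
A block is \emph{clear} if it contains fewer than $\delta\ell^d/2$ traps. Let $\Gamma$ be the union of the clear blocks. By \eqref{fe} and the Chernoff bound, there is $a\in(0,1)$ such that
\begin{equation}\label{rare}
\Prob(\text{a given block is clear}\,|\,\text{the values outside it})\le e^{-\delta\ell^d/8}\le t^{-2a}.
\end{equation}
Put $b=a/d$. We apply Section \ref{s:paths} with
\[
n=\lceil10dt\rceil,\qquad\lambda_*=-\gamma,\qquad w=t^{-b/4}.
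\]
Note that $m_K-w\ge-2\gamma$. The paths with more than $n$ jumps have weight at most $e^{-t}$, so that $U(t)-U_\Lambda\le e^{-t}$.

Let $\mathcal S_t$ be the event that every box of radius $t^b$ centred in $\Lambda$ meets at most $M$ clear blocks. By \eqref{rare} we can fix the constant $M$ so that
\begin{equation}\label{sparse}
\Prob(\mathcal S_t^c)\le|\Lambda|\,(Ct^{-a})^{M+1}\le t^{-d}.
\end{equation}
A cube of side $\ell_1$ is free of traps with conditional probability at least $t^{-1/4}$, given the values outside it. So w.h.p.\ there is such a cube in $B(0,\sqrt t)$, and its eigenvalue is at least $-d\pi^2/\ell_1^2\ge-\gamma/4$. Reaching any of its sites in unit time costs a factor of at most $e^{C\sqrt t\log t}$. By Lemma \ref{basic}(b), the event
\[
\mathcal E_t=\mathcal S_t\cap\{U_\Lambda\ge e^{-\gamma t/2}\}
\]
therefore holds w.h.p.

\begin{lemma}\label{decay}
There is a constant $\mu\in(0,1/2]$ with the following property. Let $\zeta$ be obtained from $\xi$ by removing at most $\delta\ell^d/4$ traps, and let $\Gamma$ still be defined from $\xi$. Then
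\begin{equation}\label{contract}
\E_x\exp\Big\{\int_0^{\ell^2}(\zeta(X_s)+2\gamma)ds+\frac{\mu|X_{\ell^2}-x|}{\ell}\Big\}\le1-\frac{c_0}2\qquad\text{for }x\notin\Gamma .
\end{equation}
If $\phi\ge0$ is non-zero, is supported in a finite set $D$, and satisfies $(\Delta+\zeta)\phi\ge-2\gamma\phi$, then $\Gamma\cap D\ne\emptyset$ and
\[
\phi(x)\le\|\phi\|_\infty\,e^{-\mu\,\dist(x,\Gamma\cap D)/\ell}\qquad\text{for all }x.
\]
In particular, every maximum point of $\phi$ lies in $\Gamma$.
\end{lemma}

\begin{proof}
By \eqref{kill}, the left side of \eqref{contract} is at most $e^{c_0/4}(1-c_0+\E_0[e^{\mu|X_{\ell^2}|/\ell}-1])$. Since $e^{c_0/4}(1-c_0)\le1-3c_0/4$, the bound holds for small $\mu$.

Let $\psi=e^{\mu\,\dist(\cdot,\Gamma\cap D)/\ell}$, or $\psi=1$ if $\Gamma\cap D$ is empty. We have
\[
\phi(x)\le\E_x\Big[e^{\int_0^{\ell^2}(\zeta(X_s)+2\gamma)ds}\phi(X_{\ell^2})\Big].
\]
So \eqref{contract} gives $\phi\psi\le(1-c_0/2)\max(\phi\psi)$ outside $\Gamma$. The maximum of $\phi\psi$ is therefore attained in $\Gamma\cap D$, where $\psi=1$.
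\end{proof}

\subsection{The competing cells}
Let $\mathcal K$ be the family of cells $B(y,jL)$ with $y\in L\Z^d$, $|y|\le n+L$ and $2\le j\le M+2$. A cell is \emph{clean} if no clear block comes within distance $L/4$ of $\partial K$. By Lemma \ref{decay}, clean cells are insulated. For fixed $y$, a block comes within distance $L/4$ of $\partial B(y,jL)$ for at most one value of $j$. So on $\mathcal S_t$, among any $M+1$ values of $j\le2M+2$, at least one gives a clean cell.

\begin{lemma}\label{winners}
\begin{enumerate}[\rm(a)]
\item $\sum_{K\in\mathcal K}\Prob(K\text{ wins})\le C$.
\item On $\mathcal E_t$, some clean $K\in\mathcal K$ satisfies $\lambda(K)\ge m_K-w$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) On $\mathcal S_t$, a winning cell with centre $y$ lies in a clean cell contained in $B(y,(2M+2)L)$. By Proposition \ref{race}(a), this box contains $X_t$ with $\Q$-probability above $1/2$. Any two such boxes intersect, so the number of winners is bounded. The event $\mathcal S_t^c$ contributes at most $|\mathcal K|t^{-d}\le C$, by \eqref{sparse}.

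(b) The potential $\xi-\delta\one_\Gamma$ satisfies \eqref{kill} at every site. So its total mass is at most $(1-c_0)^{\lfloor t/\ell^2\rfloor}\le e^{1-8\gamma t}$. On $\mathcal E_t$ this gives $\int e^{-\delta T_\Gamma}d\Q\le e^{-7\gamma t}$. Hence, with $\Q$-probability at least $1/2$, the path has $T_\Gamma\ge\gamma t$ and makes at most $n$ jumps.

Such a path is covered by $Ct^{1-b}$ boxes of radius $t^b$, so it meets at most $Ct^{1-b}$ clear blocks. It therefore spends time at least $c\gamma t^b\ge7P/w$ in one of them. Thus some block $\beta$ meeting $B(0,n)$ has $\Q(T_\beta\ge7P/w)\ge1/(2|\Lambda|)\ge e^{-P}$. This block lies in a clean cell of $\mathcal K$, and Proposition \ref{race}(b) applies to that cell.
\end{proof}

\section{Excluding ties}\label{s:ties}

To count the ways in which a modified configuration can arise, we need reference points that survive the modification. For $d\ge2$, an \emph{anchor} is the lexicographically first site of a clear block. For $d=1$, an \emph{anchor} is a trap with no traps among the $2\ell$ sites to its left; these sites then contain a clear block. In both cases a cell contains at most $M$ anchors on $\mathcal S_t$, and removing one trap creates at most one new anchor.

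Let $C_1=2d\log(2A+2d)+1$. Given $\e,\e'>0$, put $\rho=\lceil\e\log t\rceil$. A trap $x\in K$ is \emph{useful} if its removal raises $\lambda(K)$ by an amount in $[2t^{-C_1\e},t^{-\e'}]$, and after its removal $x$ is within distance $2\rho$ of an anchor in $K$.

\begin{lemma}\label{useful}
For every sufficiently small $\e>0$ there is $\e'>0$ such that, w.h.p., every clean $K\in\mathcal K$ with $\lambda(K)\ge m_K-w$ contains at least $\delta\rho^d/8$ useful traps.
\end{lemma}

\begin{proof}
We work on $\mathcal S_t$. Let $K$ be such a cell, with principal eigenfunction $\phi$ and maximum point $x_0$. By Lemma \ref{decay}, $x_0\in\Gamma$, so $x_0$ is at distance at least $L/4$ from $\partial K$. Since $K$ contains at most $M$ clear blocks, the same lemma gives $\phi(x_0)^2\ge c\ell^{-d}$.

\smallskip
\emph{Lower bound on the gain.} Suppose that a trap $x\in K$ lies within distance $\rho+1$ of a site where $\phi\ge(\log t)^{-C}$. By Lemma \ref{basic}(c,e), its removal raises $\lambda(K)$ by at least $2t^{-C_1\e}$.

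\smallskip
\emph{Upper bound on the gain.} Let $\rho'=\lceil\eta\rho\rceil$, with $\eta\in(0,1/4]$ chosen below. Let $\sigma$ be the exit time from $B(x,\rho')$, and put
\[
Y(x)=\E_x\,e^{\int_0^\sigma\xi^x(X_s)ds}.
\]
Before time $\sigma$ the walk visits at least $\rho'$ sites other than $x$. Keep only the first holding time at each of the first $\rho'$ such sites. Apply \eqref{fe} at these sites in turn, and then average over the independent exponential holding times. This gives
\[
\mathrm E\big[Y(x)\,\big|\,\text{the values outside }B(x,\rho')\big]\le\Big(1-\frac{\delta^2}{2d+\delta}\Big)^{\rho'}=:e^{-2c_1\rho'}.
\]
Call $x$ \emph{exposed} if $Y(x)>e^{-c_1\rho'}$. This event is determined by the values in $B(x,\rho')$, and has conditional probability at most $e^{-c_1\rho'}$ given the other values.

Suppose that $x$ is not exposed, that $B(x,\rho')\subset K$, and that
\begin{equation}\label{second}
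\E_x\,e^{\int_0^\sigma(\xi^x(X_s)+4\gamma)ds}\le C .
\end{equation}
Let $\lambda'\ge-2\gamma$ and $\phi'\le1$ be the principal eigenvalue and eigenfunction of $K$ for $\xi^x$. Since $\lambda'$ strictly exceeds the principal eigenvalue of $B(x,\rho')$, we have
\[
\phi'(x)=\E_x\Big[e^{\int_0^\sigma(\xi^x(X_s)-\lambda')ds}\phi'(X_\sigma)\Big].
\]
By Cauchy--Schwarz and \eqref{second}, $\phi'(x)^2\le CY(x)$. By Lemma \ref{basic}(e), removing $x$ then raises $\lambda(K)$ by at most $t^{-\e'}$, where $\e'=c_1\eta\e/2$.

\smallskip
\emph{The case $d\ge2$.} Here $\ell=o(\rho)$. Condition \eqref{second} holds whenever $B(x,\rho')$ avoids $\Gamma$, since by \eqref{kill} the left side is then at most $\sum_{j\ge0}e^{c_0(j+1)/2}(1-c_0)^j$. Hence a trap in $B(x_0,\rho)$ is useful unless it is exposed or lies within distance $\rho'$ of $\Gamma$.

Let $k=\lceil(d+1)/(c_1\eta\e)\rceil$. The probability that some cell of $\mathcal K$ contains $k$ exposed sites with disjoint boxes $B(x,\rho')$ is at most $|\mathcal K|(CL^d)^kt^{-d-1}\to0$. If this does not happen, the number of excluded sites is at most
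\[
k(4\rho'+1)^d+M(2\rho'+\ell)^d\le C\eta^{d-1}\rho^d/\e .
\]
Since $d\ge2$, we can choose $\eta=\eta(\e)$ to make this at most $\delta\rho^d/8$. On the other hand, $B(x_0,\rho)$ contains at least $(\rho/\ell)^d-M$ blocks that are not clear, and so at least $\delta\rho^d/4$ traps.

\smallskip
\emph{The case $d=1$.} Take $\eta=1/4$. Now $\ell\asymp\log t$, so for small $\e$ we have $\E_xe^{4\gamma\sigma}\le C$, and \eqref{second} always holds. The site $x_0$ is not a trap, by Lemma \ref{basic}(d). Let $x_-<x_0<x_+$ be the nearest traps. On $\mathcal S_t$ they are within distance $C\ell$ of $x_0$. Since $\delta\phi(x_\pm)^2\le-\lambda(K)\le2\gamma$, we have $\phi(x_\pm)\le C\ell^{-1/2}\phi(x_0)$.

On $[x_-,x_+]$, the function $\phi$ is part of a positive arch of a cosine. Its frequency $q$ is given by $2\cos q-2=\lambda(K)$, and so $q\le1/\ell$. The bound on $\phi(x_\pm)$ forces $q(x_+-x_-)\ge\pi-C\ell^{-1/2}$. Hence
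\[
q\ge c/\ell,\qquad x_+-x_-\ge\pi/q-C\sqrt\ell .
\]
In particular $x_+$ is an anchor. Also $\phi(x_+-1)\ge\phi(x_0)/(C\ell)$, by concavity. So every trap in $(x_++\rho/2,x_++\rho]$ that is not exposed is useful. It remains to show that there are enough of them.

A trap-free interval of $j$ sites has eigenvalue $\nu(j)=2\cos(\pi/(j+1))-2$. Let $I=(x_-,x_+)$, and let $g=\lceil C\sqrt\ell\rceil$ with $C$ large. The bounds above give $\nu(|I|+g)\ge\lambda(K)+c\ell^{-3}\ge m_K$. Thus the event
\[
\mathcal B_{K,I}=\{I\text{ contains no traps, }\nu(|I|+g)\ge m_K\}
\]
occurs for some interval $I\subset K$ at distance at least $L/8$ from $\partial K$.

Now fix $K$ and such an interval $I$, and write $x_+=\max I+1$. On $\mathcal B_{K,I}$, removing all traps from the $g$ sites to the left of $I$ makes $K$ win. So $\Prob(\mathcal B_{K,I})\le\delta^{-g}\Prob(K\text{ wins})$, by \eqref{switch}. The event $\mathcal B_{K,I}$ is determined by the values in $I$ and outside $K$. Conditionally on it, with probability at least $1-t^{-c\e}$, the interval $(x_++\rho/2,x_++\rho]$ contains at least $\delta\rho/8$ traps and no exposed site. We sum over $I$ and $K$ and use Lemma \ref{winners}(a). The probability of failure is at most $CL^2\delta^{-g}t^{-c\e}$, which tends to zero because $g=O(\sqrt{\log t})$.
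\end{proof}

\begin{prop}\label{noties}
W.h.p.\ some clean cell of $\mathcal K$ wins.
\end{prop}

\begin{proof}
Fix an integer $J$. Choose $\e_1,\dots,\e_J$ successively, with $\e_j'$ given by Lemma \ref{useful}, so that $C_1\e_1<b/4$ and $C_1\e_{j+1}<\e_j'$. The intervals
\[
I_j=[t^{-C_1\e_j},t^{-\e_j'}],\qquad 1\le j\le J,
\]
are then disjoint and lie to the right of $w$. Let $\mathcal R$ be the event that $\mathcal E_t$ holds and that the conclusion of Lemma \ref{useful} holds for all $J$ choices. For $K\in\mathcal K$, let
\[
\mathcal N_K=\mathcal R\cap\{K\text{ is clean, }m_K-w\le\lambda(K)<m_K\}.
\]

Fix $j$, and let $\rho=\lceil\e_j\log t\rceil$. For $x\in K$, let $\mathcal I_x$ be the event that $\lambda(K)-m_K\in I_j$, that $K$ contains at most $M+1$ anchors, and that one of them is within distance $2\rho$ of $x$. Removing a trap in $K$ does not change $m_K$. So if $\mathcal N_K$ occurs and $x$ is useful, then $\xi^x\in\mathcal I_x$. By \eqref{switch},
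\begin{align*}
\frac{\delta\rho^d}8\,\Prob(\mathcal N_K)&\le\sum_{x\in K}\Prob(\xi^x\in\mathcal I_x)\le\delta^{-1}\sum_{x\in K}\Prob(\mathcal I_x)\\
&\le\delta^{-1}(M+1)(4\rho+1)^d\,\Prob\big(\lambda(K)-m_K\in I_j\big).
\end{align*}
Thus $\Prob(\mathcal N_K)\le C\,\Prob(\lambda(K)-m_K\in I_j)$, where $C$ depends on neither $j$ nor $J$. Summing over $j$ gives
\[
\Prob(\mathcal N_K)\le\frac CJ\,\Prob(K\text{ wins}).
\]
By Lemma \ref{winners}, the probability that no clean cell wins is at most
\[
\Prob(\mathcal R^c)+\sum_{K\in\mathcal K}\Prob(\mathcal N_K)\le o(1)+C/J .
\]
Since $J$ is arbitrary, the proof is complete.
\end{proof}

\section{The size of the island}\label{s:size}

A winning cell could still contain several distant clear blocks. We show that this is unlikely, because a spare clear block costs more probability than a small improvement of the eigenvalue.

\begin{lemma}\label{improve}
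For $K\in\mathcal K$ and $\eta>0$, let $\mathcal B_K$ be the event that $K$ is clean, contains at most $M+1$ clear blocks, and satisfies $\lambda(K)\ge m_K-\eta\ell^{-2}$. If $\eta$ is a sufficiently small constant, then $\Prob(\mathcal B_K)\le t^a\,\Prob(K\text{ wins})$.
\end{lemma}

\begin{proof}
Take $\eta\le c_0/16$, so that $\lambda(K)\ge-2\gamma$ on $\mathcal B_K$. We remove traps one at a time, keeping $\Gamma$ fixed. Suppose that at most $\delta\ell^d/4$ have been removed. Let $\lambda$ and $\phi$ be the current principal eigenvalue and eigenfunction of $K$, and let $x_0$ be a maximum point. By Lemma \ref{decay}, $x_0\in\Gamma$ and $\phi(x_0)^2\ge c\ell^{-d}$.

Let $y$ be a remaining trap nearest to $x_0$ in the Euclidean norm $\|\cdot\|$, and let $r=\|y-x_0\|$. Every block that is not clear still contains a trap, so $r\le C\ell$. We claim that
\begin{equation}\label{hopf}
\phi(y)\ge c\,\phi(x_0)/\ell .
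\end{equation}
If $r$ is bounded, this follows from Lemma \ref{basic}(c). So assume that $r$ is large. In the ball $O=\{\|z-x_0\|<r\}\subset K$ we have $\Delta\phi=\lambda\phi\le0$.

Let $s=(\e_1r)^2$ with $\e_1$ a small constant. Then $\E_{x_0}\phi(X_s)\ge e^{s\lambda}\phi(x_0)\ge\frac34\phi(x_0)$. Moreover, a walk started within distance $r/2$ of $x_0$ leaves $O$ by time $s$ with probability at most $1/8$. Next choose $\e_2<1/2$ so small that, for $\|z-x_0\|\le\e_2r$, the laws of $X_s$ under $\P_z$ and $\P_{x_0}$ differ by at most $1/8$. For these $z$,
\[
\phi(z)\ge\E_z[\phi(X_s);X_{[0,s]}\subset O]\ge\tfrac12\phi(x_0).
\]
Let $K_0=d/\e_2^2$ and $f(z)=e^{-K_0\|z-x_0\|^2/r^2}-e^{-K_0}$. Using $\cosh v\ge1+v^2/2$, we obtain
\[
\Delta f(z)\ge2e^{-K_0\|z-x_0\|^2/r^2}\Big[e^{-K_0/r^2}\Big(d+\frac{2K_0^2\|z-x_0\|^2}{r^4}\Big)-d\Big].
\]
This is non-negative when $\|z-x_0\|\ge\e_2r$ and $r^2\ge K_0$. Also $f\le1$ everywhere, and $f\le0$ outside $O$. The maximum principle gives $\phi\ge\frac12\phi(x_0)f$. The trap $y$ has a neighbour $y'$ with $\|y'-x_0\|^2\le r^2-r/\sqrt d$, and there $f(y')\ge c/r$. Now Lemma \ref{basic}(c) gives \eqref{hopf}.

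By \eqref{hopf} and Lemma \ref{basic}(e), removing $y$ raises the eigenvalue by at least $c_2\ell^{-d-2}$, where $c_2$ does not depend on $\eta$. Let $k=\lceil\eta\ell^d/c_2\rceil$, which is at most $\delta\ell^d/4$ for small $\eta$. After $k$ removals, $K$ wins. The removed set lies within distance $C\ell$ of at most $M+1$ blocks in $K$. So it belongs to a deterministic family of at most $(CL^d)^{M+1}\binom{\lceil C\ell^d\rceil}{k}$ sets of size $k$. By \eqref{switch},
\[
\Prob(\mathcal B_K)\le(CL^d)^{M+1}\Big(\frac{C\ell^d}{\delta k}\Big)^k\,\Prob(K\text{ wins}).
\]
The prefactor is at most $t^{C\eta\log(1/\eta)+o(1)}$, which is below $t^a$ for small $\eta$.
\end{proof}

\begin{prop}\label{cluster}
There is a constant $R$ such that, w.h.p., $\Gamma\cap K$ has diameter at most $R\ell$ for every clean winning $K\in\mathcal K$.
\end{prop}

\begin{proof}
Suppose that $\mathcal S_t$ holds, that $K$ is clean and wins, and that $\Gamma\cap K$ has diameter above $R\ell$. Then $\Gamma\cap K$ splits into two non-empty unions of blocks, $\Gamma_1$ and $\Gamma_2$, at distance at least $R'\ell$, where $R'=R/M-1$. Let $\chi_1$ and $\chi_2$ be the sine and cosine of $\frac\pi2\min\{1,\dist(\cdot,\Gamma_1)/(R'\ell)\}$, so that $\chi_i$ vanishes on $\Gamma_i$. For the principal eigenfunction $\phi$ of $K$, the IMS localisation formula reads
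\[
\sum_{i=1}^2\langle\chi_i\phi,H\chi_i\phi\rangle=\lambda(K)-\sum_{\{x,y\}:\,x\sim y}\phi(x)\phi(y)\sum_{i=1}^2(\chi_i(x)-\chi_i(y))^2 .
\]
The right side is at least $\lambda(K)-C(R'\ell)^{-2}$. Fix $\eta$ as in Lemma \ref{improve} and take $R$ large. Then $\lambda(K\setminus\beta)\ge m_K-\eta\ell^{-2}$ for some clear block $\beta\subset K$.

Now fix a block $\beta\subset K$ at distance more than $L/4$ from $\partial K$. Consider the event that $\lambda(K\setminus\beta)\ge m_K-\eta\ell^{-2}$, that $K$ is clean, and that $K$ contains at most $M$ clear blocks other than $\beta$. It is contained in $\mathcal B_K$ and is determined by the values outside $\beta$. By \eqref{rare} and Lemma \ref{improve}, the probability that it occurs and that $\beta$ is clear is at most $t^{-a}\Prob(K\text{ wins})$. Summing over $\beta$ and $K$ gives at most $CL^dt^{-a}\to0$, by Lemma \ref{winners}(a).
\end{proof}

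\subsection{Completion of the proof of Theorem \ref{main1}}
By Propositions \ref{noties} and \ref{cluster}, we may assume that $\mathcal E_t$ holds and that there is a clean winning cell $K$ for which $\Gamma\cap K$ has diameter at most $R\ell$. This set is non-empty by Lemma \ref{decay}, and we let $Z_t$ be one of its points.

Let $k$ be a high class with $x_k\in K$. Then $x_k\in\Gamma$, by Lemma \ref{decay}. We claim that
\begin{equation}\label{profile}
v_k(s,y)\le C\ell^{-d}e^{-\mu\,\dist(y,\Gamma)/\ell}\qquad\text{for }s\ge\ell^2 .
\end{equation}
For $s\le2\ell^2$ we have $v_k(s,y)\le e\,\P_{x_k}(X_s=y)$, so \eqref{profile} follows from the random walk bounds. For all $s\ge\ell^2$ and all $y$, the spectral theorem gives
\[
p_s^{D_k}(x_k,y)\le e^{(s-\ell^2)\lambda_k}\,\big\|p^{D_k}_{\ell^2/2}(x_k,\cdot)\big\|_2\,\big\|p^{D_k}_{\ell^2/2}(y,\cdot)\big\|_2\le C\ell^{-d}e^{s\lambda_k}.
\]
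This proves \eqref{profile} for $y\in\Gamma$. For $y\notin\Gamma$, the symmetry of the kernel gives
\[
v_k(s+\ell^2,y)\le\E_y\Big[e^{\int_0^{\ell^2}(\xi(X_{s'})+2\gamma)ds'}\,v_k(s,X_{\ell^2})\Big].
\]
By \eqref{contract}, the bound \eqref{profile} passes from $s$ to $s+\ell^2$ with the same constant. The claim follows by induction.

For $y\in K$ we have $\dist(y,\Gamma)\ge\min\{|y-Z_t|-R\ell,\,L/4\}$. We use \eqref{profile} for $s\ge\ell^2$, the random walk bounds for $s\le\ell^2$, and Lemma \ref{compare}(a) for $y\notin K$. This yields
\begin{equation}\label{tail}
\sum_{|y-Z_t|\ge r\ell}v_k(s,y)\le Ce^{-cr}+2t^{-2}\qquad\text{for all }s\le t,\ r\ge0 .
\end{equation}
Now \eqref{loc} follows from \eqref{end}, Proposition \ref{race}(a) and $U(t)-U_\Lambda\le e^{-t/2}U_\Lambda$.

For the last assertion, let $U'$ be the total weight in $\Lambda$ at time $t-\ell^2$. The upper bound in \eqref{uk} applies at this earlier time too, and $b_k$ can only decrease. So a high class $k$ contributes at most $e\,U^{(k)}\sup_{s\le t}\sum_yv_k(s,y)$ to $U'$. By \eqref{tail}, the high classes with $x_k\in K$ contribute at most $CU_\Lambda$ in total. By \eqref{vk} and Proposition \ref{race}(a), the remaining classes contribute at most $C|\Lambda|^{1/2}(e^{-P}U_\Lambda+V_K)\le U_\Lambda$. Hence
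\[
u(t,z)\le U'\max_{y}\P_y(X_{\ell^2}=z)+e^{-t}\le C\ell^{-d}U(t).
\]
Since $\ell^d\asymp\log t$, the proof is complete.\qed

\section{Complete localisation for unbounded potentials}\label{s:unb}

Assume (H1)--(H3). Let $N=t^{1/\theta_c}$, fix a small $\e>0$, and write $h_j=h(N^{1-j\e})$. For both types of height function we have $h_j-h_{j'}\to\infty$ when $j<j'$. We apply Section \ref{s:paths} with
\[
n=\lceil N^{1+\e}\rceil,\qquad\lambda_*=h_2,\qquad w=7PN^{10d\e}/t,
\]
and with $A$ a large power of $t$. Let $\Gamma=\{z\in\Lambda:\xi(z)>h_3\}$ and $K_z=B(z,L)$.

\begin{lemma}\label{typical}
If $\e$ is small enough, the following hold w.h.p.
\begin{enumerate}[\rm(a)]
\item On $\Lambda$ we have $|\xi|\le A-1$ and $\xi\le h_{-2}$. Also $|\Gamma|\le N^{5d\e}$, and the points of $\Gamma$ are more than $3L$ apart.
\item The paths with more than $n$ jumps have total weight at most one.
\item $U_\Lambda\ge e^{t(\lambda_*+1)}$.
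\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from (H1), Markov's inequality and (H2).

By (H1) and the Borel--Cantelli lemma along dyadic scales, $\max_{|z|\le j}\xi(z)\le j^{1-\theta_c+o(1)}$ almost surely. In particular the Feynman--Kac solution is finite. W.h.p.\ we then have $t\max_{|z|\le j}\xi(z)\le j$ for all $j\ge n$. The walk makes exactly $j\ge n$ jumps with probability at most $(2det/j)^j\le e^{-2j}$. This gives (b).

For (c), fix $\e'\in(0,\theta_c\e/2)$. By (H1), w.h.p.\ some $z\in B(0,N^{1-\e})$ has $\xi(z)>h'$, where $h'=h(N^{1-\e-\e'})$. Going to $z$ in time $1/A$ and staying there gives
\[
\log U_\Lambda\ge t(h'-2d)-CN^{1-\e}\log t .
\]
For both types of height function, $h'-h_2\to\infty$ and $N^{1-\e}\log t=o(t(h'-h_2))$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{main2}}
We work on the event of Lemma \ref{typical}. Suppose that $\phi\ge0$ is supported in $\Lambda$ and that $H\phi\ge(\lambda_*-w)\phi$. For $y\notin\Gamma$ we have $\phi(y)\le\eta_t\max_{x\sim y}\phi(x)$, where $\eta_t=2d/(h_2-h_3)\to0$. Hence
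\begin{equation}\label{fast}
\phi(y)\le\eta_t^{\,\dist(y,\Gamma)}\|\phi\|_\infty .
\end{equation}
In particular, $K_z$ is insulated for every $z\in\Gamma\cap B(0,n)$.

By Lemma \ref{typical}(b,c), with $\Q$-probability at least $1/2$ the path makes at most $n$ jumps and has $\int_0^t\xi(X_s)ds>th_2$. This integral is at most $th_3+h_{-2}T_\Gamma$. So such a path has $T_\Gamma\ge tN^{-5\e}$, and it spends time at least $tN^{-10d\e}=7P/w$ at some point of $\Gamma$. By Proposition \ref{race}(b), some $z\in\Gamma\cap B(0,n)$ satisfies $\lambda(K_z)\ge m_{K_z}-w$.

Suppose that $K_z$ does not win. Let $\bar m_z$ be the infimum of the values $v\ge0$ for which $K_z$ wins when $\xi(z)$ is replaced by $v$. This variable is $\mathcal F_z$-measurable. By Lemma \ref{basic}(d), the principal eigenfunction of $K_z$ is maximal at $z$, so its square there is at least $1/|K_z|$. For small $\e$, Lemma \ref{basic}(e) gives
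\[
0\le\bar m_z-\xi(z)\le|K_z|\,w\le(N^{1-3\e})^{-\theta},
\]
because $w=N^{-\theta_c+10d\e+o(1)}$ and $\theta<\theta_c$. By (H3), the probability that this happens for some $z\in\Gamma$ is at most $|\Lambda|\,N^{-(1-3\e)(d+\kappa)}$. This tends to zero for small $\e$.

Thus w.h.p.\ $K_z$ wins for some $z\in\Gamma\cap B(0,n)$. By Proposition \ref{race}(a), the path is attached to $K_z$ with $\Q$-probability tending to one. A high class with $x_k\in K_z$ has $x_k=z$, by Lemma \ref{basic}(d). By \eqref{end}, \eqref{vk}, \eqref{fast} and Lemma \ref{compare}(a),
\[
\Q(X_t\ne z\,|\,\text{class }k)\le t^{-2}+\sum_{y\ne z}\eta_t^{|y-z|}\to0 .
\]
Finally $U(t)-U_\Lambda\le1=o(U_\Lambda)$, by Lemma \ref{typical}(b,c). Hence $u(t,z)/U(t)\to1$ in probability.\qed

\subsection{Proof of Corollary \ref{examples}}
(a) We may assume that the field is centred. Changing $h$ by a constant factor, we may also assume that it has unit variance. Take $h(n)=\sqrt{2d\log n}$, and let $\sigma^2>0$ be the conditional variance. The tail and moment bounds in (H1) are immediate. The lower bound on the maximum follows from Slepian's inequality, applied on a sublattice on which all covariances are small.

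For $x\ne y$ we have $\mathrm{Var}(\xi(x)+\xi(y))=4-\mathrm{Var}(\xi(x)-\xi(y))\le4-\sigma^2$. So both values exceed $h(n)$ with probability at most $n^{-4d/(4-\sigma^2)}$, which gives (H2).

A Gaussian density $f$ of variance $\sigma^2$ satisfies $f(v)\le C\int_{v-1}^{v+1}f$ for all $v$. Conditioning on $\mathcal F_z$, we bound the probability in (H3) by $Cn^{-\theta}\Prob(\xi(z)>h(n)-1)=n^{-d-\theta+o(1)}$.

(b) Let $h(n)$ be the upper $n^{-d}$-quantile of the reference law. Given $\mathcal F_z$, the probability that $\xi(z)>h(n)$ is comparable to $n^{-d}$. This gives (H1) and (H2). The conditional density is at most $n^{-d+o(1)}$ above $h(n)$, which gives (H3).

(c) Take $h(n)=n^{d/\alpha}$. Condition (H1) holds because the values in $\{z_1>0\}$ are independent. Two values are independent unless their sites are mirror images. Only $n^{(d-1)(1+\kappa)+o(1)}$ mirror pairs in $B(0,n^{1+\kappa})$ are within distance $(\log n)^5$. So (H2) holds for small $\kappa$.

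For (H3), choose $\theta\in(\theta',\theta_c)$, and condition on $\zeta$ and on $\{\omega(y):y\ne z\}$. The probability in question is at most
\[
2n^{-\theta}(1+|z|)^{\theta'}\,\Prob(\zeta(z)>h(n)-1)\le Cn^{-d-\theta+\theta'(1+\kappa)},
\]
which is below $n^{-d-\kappa}$ for small $\kappa$ and large $n$.\qed

\end{document}
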